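\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\dR}{\operatorname{dR}}
\newcommand{\TC}{\operatorname{TC}}
\newcommand{\can}{\operatorname{can}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\cofib}{\operatorname{cofib}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\rig}{\mathrm{rig}}

\title{On the $K$-theory of isolated hypersurface singularities}
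\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

\noindent Let $k$ be a perfect field of characteristic $p>0$. The higher $K$-groups of singular hypersurfaces over $k$ have been evaluated for a short list of equations. Hesselholt and Madsen treated $x^e$ \cite{HM}, Hesselholt treated $xy$ \cite{HAxes}, and Hesselholt and Nikolaus treated the cusps $x^a-y^b$ \cite{HN}. The first calculation was later simplified by Speirs \cite{Speirs} and recast in terms of syntomic cohomology by Mathew \cite{Mathew} and Sulyma \cite{Sulyma}. For other coefficient rings see \cite{Riggenbach, Bouis}. All of these rings are pointed monoid algebras, and the proofs depend on that fact. In this paper we consider an arbitrary isolated hypersurface singularity of arbitrary dimension. Above the dimension, we show that its $p$-primary $K$-theory is concentrated in one parity, and that over a finite field the orders of the remaining groups are given by the vanishing cycles. For weighted homogeneous equations of degree prime to $p$ we determine the groups themselves.

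Throughout, $d\geq 0$ and $N=d+1$. We fix a non-zero $f\in k[z_1,\dots,z_N]$ such that the origin $x$ is an isolated singular point of the hypersurface $f=0$, and we let $R$ be the local ring of the hypersurface at $x$. We write $G\{p\}$ for the $p$-primary torsion subgroup of an abelian group $G$.

\begin{theorem}\label{Vanishing}
For $n>d$, the group $K_n(R)\{p\}$ has finite exponent, and $K_n(R)$ is the direct sum of this group and a uniquely $p$-divisible group. If in addition $n\equiv d \pmod 2$, then $K_n(R)\{p\}=0$.
\end{theorem}

Suppose next that $k=\FF_q$. By a \emph{smoothing} of $f$ we mean a polynomial $F(s,z)$ with $F(0,z)=f$ such that $s\colon\{F=0\}\to\mathbb{A}^1$ is smooth in a punctured neighbourhood of $x$. Smoothings always exist, and $f-s$ is one if $f$ has an isolated critical point. For $\ell\neq p$, the $\QQ_\ell$-adic vanishing cycles of a smoothing at $x$ are concentrated in degree $d$ \cite{SGA7, Illusie}. Call this vector space $\Phi$, and let $\Fr$ be a lift of the geometric Frobenius to the absolute Galois group of $k(\!(s)\!)$.

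\begin{theorem}\label{Orders}
Let $k=\FF_q$ and $\mu=\dim\Phi$. The number $\det(\Fr\mid\Phi)^2$ is a power of $p$, say $q^{2\nu}$, and for every $i>d$
\[
\#\,K_{2i-d-1}(R)\{p\}=q^{\,i\mu-\nu}.
\]
\end{theorem}

Neither theorem has a tameness hypothesis. For example, a reduced plane curve singularity with delta invariant $\delta$ and $b$ geometric branches has $\mu=2\delta-b+1$ and $\nu=\delta$. For a rational double point, $\mu=\nu$ is the rank of the Dynkin diagram. See Remark~\ref{Examples}.

Finally, let $k$ be any perfect field of characteristic $p$, and suppose that $f$ is homogeneous of degree $e$ for positive integral weights $w_1,\dots,w_N$. Put $A=k[z]/(f)$ and $\fm=(z_1,\dots,z_N)$. Define integers $c_r$ and $h_i(m)$ by
\[
\prod_{l=1}^N\frac{T^{w_l}-T^e}{1-T^{w_l}}=\sum_r c_rT^r,
\qquad h_i(m)=\sum_{j\leq i}c_{m+(N-j)e}.
\]

\begin{theorem}\label{Groups}
Suppose that $p\nmid e$. For every $i>d$ there is an isomorphism
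\[
K_{2i-d-1}(A,\fm)\simeq\bigoplus_{m\geq 1}W_{v_p(m)+1}(k)^{\oplus (h_i(m)-h_i(pm))},
\]
and $K_{2i-d}(A,\fm)=0$. If all $w_l=1$ and $p\geq de$, then this holds for every $i\in\ZZ$.
\end{theorem}

In particular, these groups depend on the weights and the degree but not on the coefficients of $f$. When $p\nmid e$, the equations $x^e$, $xy$ and $x^a-y^b$ give back the three calculations above. A new case is the $E_8$-singularity. For $p>5$ and $r\geq 2$ the theorem reads
\[
K_{2r-1}\bigl(k[x,y,z]/(x^2+y^3+z^5),\fm\bigr)\simeq
\WW_{30r}(k)/\bigl(V_2\WW_{15r}(k)+V_3\WW_{10r}(k)+V_5\WW_{6r}(k)\bigr).
\]

Here is an outline of the proofs. The cyclotomic trace reduces everything to the syntomic complexes
\[
\ZZ_p(i)=\fib(\varphi_i-\can\colon\cN^i\to\cN^0)
\]
of Bhatt, Morrow and Scholze \cite{BMS}. For $i>d$ these are supported at the singular point, so the depth of $R$ bounds their cohomology from below. They are bounded from above because the Hodge and conjugate filtrations together span the top derived de Rham cohomology. The two bounds leave one non-zero group. To find its order, we place the singularity on a projective hypersurface and extend Milne's formula for zeta values \cite{Milne}, in weights above the dimension, to singular local complete intersections. The crystalline cohomology of such a scheme is not finitely generated, but the Frobenius is a completely continuous operator, as in the work of Dwork and Serre \cite{Serre}. In the weighted homogeneous case we determine the Nygaard filtration on local cohomology one weight at a time, by the induction on the $p$-adic valuation of the weight used in \cite{Speirs}. We view the Nygaard filtration as a gauge in the sense of Fontaine and Jannsen \cite{FJ}.

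Antieau, Krause and Nikolaus \cite{AKN} proved vanishing in large even degrees, and a formula for the orders, for the rings $\cO_K/\varpi^n$. Their results are the mixed characteristic counterpart of the case $d=0$ of Theorems~\ref{Vanishing} and~\ref{Orders}, and their proof also plays $\can$ and $\varphi$ against each other. In characteristic zero, the $K$-theory of cones was evaluated in \cite{CHWW}. We do not treat mixed characteristic, and we do not determine the group structure outside the setting of Theorem~\ref{Groups}.

\section{The Nygaard filtration}

\noindent
This section recalls what we need from \cite[Section 8]{BMS} and \cite[Section 5]{AMMN}. Complexes are indexed cohomologically, quotients of complexes are derived, and $W=W(k)$.

For a $k$-algebra $B$, let $L\Omega^j_B$ be the $j$th exterior power of the cotangent complex and let $\dR_B$ be the derived de Rham complex over $k$, not Hodge completed. It has a decreasing Hodge filtration $F^j$ and an increasing, exhaustive conjugate filtration $C_j$. Up to Frobenius twist, both have graded pieces $L\Omega_B^j[-j]$.

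Let $\cN^j(B)$ be the $j$th step of the Nygaard filtration on the $p$-completed derived de Rham--Witt complex, with $\cN^j=\cN^0$ for $j\leq 0$. There are maps
\[
t\colon\cN^{j+1}\to\cN^j,\qquad u\colon\cN^j\to\cN^{j+1},\qquad \varphi_j\colon\cN^j\to\cN^0,
\]
induced by the inclusion, by multiplication by $p$, and by the divided Frobenius. They satisfy $ut=tu=p$ and $\varphi_{j+1}u=\varphi_j$. We put $\can=t^j\colon\cN^j\to\cN^0$. Thus $\cN=\bigoplus_j\cN^j$ is a graded module over
\[
\Lambda=W[u,t]/(ut-p),\qquad |u|=1,\quad |t|=-1 .
\]
We have $\cN^0/p\simeq\dR$, and there are cofiber sequences
\begin{equation}\label{Cofiber}
\cN^{j-1}\xrightarrow{u}\cN^j\to F^j\dR,\qquad \cN^{j+1}\xrightarrow{t}\cN^j\to C_j\dR,
\end{equation}
whose second maps lift the reductions modulo $p$ of $\can$ and $\varphi_j$, respectively. Hence the degree $j$ part of $\cN/(u,t)$ is $L\Omega^j[-j]$, and there are cofiber sequences
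\begin{equation}\label{CofiberModP}
C_{j-1}\dR\to\cN^j/p\to F^j\dR,\qquad F^{j+1}\dR\to\cN^j/p\to C_j\dR .
\end{equation}
The maps $\varphi_j$ identify the $p$-completed colimit of the $\cN^j$ along $u$ with $\cN^0$. These statements hold for smooth algebras by \cite[Section 8.1]{BMS}, and they pass to all algebras by left Kan extension.

The functors above satisfy \'etale descent, so they are defined on schemes. We write $R\Gamma_x$ for cohomology with support in $x$, that is, for the fiber of the restriction to the complement of $x$. It depends only on the henselization at $x$.

On a smooth $k$-scheme, $\ZZ_p(i)/p$ is the \'etale cohomology of $\Omega^i_{\log}[-i]$. So there $\ZZ_p(i)$ lies in degrees $\geq i$, and it vanishes if $i$ exceeds the dimension. For a local complete intersection, the $p$-complete spectrum $\TC$ has a natural complete filtration with graded pieces $\ZZ_p(i)[2i]$ for $i\geq 0$ \cite[Theorem 1.12]{BMS}.

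If $B$ is $\ZZ$-graded, then $\cN^j(B)$ is the $p$-completed sum of pieces $\cN^j(B)_m$ indexed by the weights $m\in\ZZ$. To see this, resolve $B$ by graded polynomial algebras. The de Rham--Witt complex of such an algebra is graded by $\ZZ[1/p]$, and the non-integral weights are acyclic by \eqref{CofiberModP} and the Cartier isomorphism. The maps $u$ and $t$ preserve weights, and $\varphi_j$ multiplies them by $p$.

\begin{lemma}\label{Euler}
Multiplication by $mt$ on $\cN(B)_m$ is null-homotopic, naturally in the graded algebra $B$.
\end{lemma}

\begin{proof}
For a smooth algebra with a lift to $W$ and a lift of Frobenius, $\cN^j$ is the subcomplex $p^{\max(j-\bullet,0)}\Omega^\bullet$ of the completed de Rham complex of the lift \cite[Proposition 8.7]{BMS}. This has two consequences. First, $\cN(B[s^{\pm1}])$ is the completed tensor product of $\cN(B)$ and $\cN(k[s^{\pm1}])$ over $\Lambda$, as one checks for polynomial algebras $B$. Second, $\cN(k[s^{\pm1}])_m$ is the complex
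\[
\Lambda\cdot s^m\xrightarrow{\ mt\ }\Lambda\cdot s^m\,d\log s,
\]
on which $mt$ is null-homotopic.

Grade $B[s^{\pm1}]$ by the powers of $s$ alone. The map $B\to B[s^{\pm1}]$ sending $b$ to $bs^{|b|}$ is then graded, and $s\mapsto 1$ is an ungraded retraction of it. It follows that $\cN(B)_m$ is a natural retract of $\cN(B)\otimes_\Lambda\cN(k[s^{\pm1}])_m$.
\end{proof}

\section{Derived de Rham cohomology of a hypersurface}

\noindent
In this section $Q$ is a localization of $k[z_1,\dots,z_N]$ whose spectrum contains $x$, and $B=Q/(f)$. Since $L\Omega^1_B$ is the cone of $df\colon B\to B\otimes_Q\Omega^1_Q$, we have
\begin{equation}\label{Koszul}
L\Omega^j_B[-j]\simeq\bigl(B\xrightarrow{df}B\otimes_Q\Omega_Q^1\xrightarrow{df}\cdots\xrightarrow{df}B\otimes_Q\Omega^j_Q\bigr),
\end{equation}
with $B$ in degree zero.

\begin{lemma}\label{Bounds}
\begin{enumerate}
\item The complexes $\dR_B$, $F^j\dR_B$, $C_j\dR_B$ and $\cN^j(B)/p$ lie in degrees $\leq N$, and their cohomology with support in $x$ lies in degrees $\geq d$.
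\item If $a\geq N$ and $b-N\leq p(a-N+1)$, then the map
\[
H^N(C_a\dR_B)\oplus H^N(F^b\dR_B)\to H^N(\dR_B)
\]
is surjective.
\end{enumerate}
\end{lemma}

\begin{proof}
The complex \eqref{Koszul} consists of free modules in degrees between $0$ and $N$, and $B$ has depth $d$ at $x$. This gives both bounds for $L\Omega^j_B[-j]$, and hence for $C_j\dR_B$, for $\dR_B$ and for $\dR_B/F^j$. The lower bound for $F^j\dR_B$ follows.

For a polynomial $Q$-algebra $P$, filter $\Omega^\bullet_{P/k}$ by the powers of the ideal generated by $\Omega^1_Q$. By left Kan extension, $F^j\dR_B$ acquires a finite filtration with graded pieces
\[
F^{j-l}\dR_{B/Q}\otimes_Q\Omega^l_Q[-l],\qquad 0\leq l\leq N.
\]
Now $\dR_{B/Q}$ is the base change along $y\mapsto f$ of $\dR_{k/k[y]}$. The latter is the divided power algebra $k\langle y\rangle$, placed in degree zero. Its Hodge filtration $F^r$ is spanned by the $\gamma_n(y)$ with $n\geq r$, and its conjugate filtration $C_s$ is spanned by the $\gamma_n(y)$ with $n<p(s+1)$ \cite[Section 3]{Bhatt}. So $F^j\dR_B$ lies in degrees $\leq N$. The bounds for $\cN^j/p$ now follow from \eqref{CofiberModP}, and (1) is proved.

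The same filtration shows that
\[
\iota\colon\dR_{B/Q}\otimes_Q\Omega^N_Q[-N]\to\dR_B
\]
is surjective on $H^N$. This map is left Kan extended from the inclusions of complexes $\Omega^\bullet_{P/Q}\otimes_Q\Omega^N_Q[-N]\subset\Omega^\bullet_{P/k}$. It therefore carries $F^r$ to $F^{r+N}$ and $C_s$ to $C_{s+N}$. Since $C_s+F^r=k\langle y\rangle$ whenever $r\leq p(s+1)$, we obtain (2).
\end{proof}

\begin{proposition}\label{TwoDegrees}
Suppose that $x$ is the only singular point of $\operatorname{Spec}B$.
\begin{enumerate}
\item If $i\leq d$, then $\ZZ_p(i)(B)$ lies in degrees $\geq i$.
\item If $i>d$, then $\ZZ_p(i)(B)\simeq R\Gamma_x\ZZ_p(i)\simeq\ZZ_p(i)(R)$. This complex lies in degrees $d$ and $d+1$, and its cohomology in degree $d$ is torsion-free.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{Bounds}, the complex $R\Gamma_x\ZZ_p(i)/p$ lies in degrees $\geq d$ for all $i$. So the $p$-complete complex $R\Gamma_x\ZZ_p(i)$ lies in degrees $\geq d$ and has torsion-free $H^d$. On the smooth complement of $x$, the complex $\ZZ_p(i)$ lies in degrees $\geq i$, and it vanishes for $i>d$. This proves everything except the upper bound in (2).

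For the upper bound we may take $B=R$. By Lemma~\ref{Bounds}(1), it suffices to show that the cokernel $E$ of
\[
\varphi_i-\can\colon H^N(\cN^i(R)/p)\to H^N(\dR_R)
\]
vanishes. Modulo $p$ we have $(\varphi_i-\can)t=-\can$ and $(\varphi_i-\can)u=\varphi_{i-1}$. By \eqref{CofiberModP} and Lemma~\ref{Bounds}(1), the maps $\cN^{i+1}/p\to F^{i+1}\dR$ and $\cN^{i-1}/p\to C_{i-1}\dR$ are surjective on $H^N$. Hence $H^N(F^{i+1}\dR_R)$ and $H^N(C_{i-1}\dR_R)$ map to zero in $E$. If $i>N$, then $i+1-N\leq p(i-N)$, so $E=0$ by Lemma~\ref{Bounds}(2).

It remains to treat $i=N$. Since $\iota$ is surjective on $H^N$ and $H^N(F^{N+1}\dR_R)$ maps to zero in $E$, the natural map $\Omega^N_Q\to E$ is surjective and kills $f\Omega^N_Q$. It also kills exact forms, and so it kills $df\wedge\eta=d(f\eta)-f\,d\eta$. Thus it factors through $\Omega^N_R$, which has finite length. On the smooth algebra $Q$, the divided Frobenius $\varphi_N$ induces the inverse Cartier operator. By naturality, the forms
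\[
g\,dz_1\cdots dz_N\qquad\text{and}\qquad g^p(z_1\cdots z_N)^{p-1}dz_1\cdots dz_N
\]
have the same image in $E$. Iterating this, we reach a form that vanishes in $\Omega^N_R$. So $E=0$.
\end{proof}

\section{Syntomic cohomology and zeta values}

\noindent
In this section $X\subset\PP^n_k$ is a closed subscheme of dimension $d$ which is a local complete intersection. It need not be reduced. We use three facts about its rigid cohomology $H^*_{\rig}(X)$. It is finite-dimensional \cite{Berthelot}. The Frobenius $\varphi$ acts bijectively on it, with slopes in $[0,d]$ \cite{CLS}. If $k$ is finite, then by \cite{ELS}, applied to $X$ as a scheme over $\FF_p$,
\begin{equation}\label{Trace}
\zeta(X,s)=\prod_a{\det}_{\QQ_p}\bigl(1-p^{-s}\varphi\mid H^a_{\rig}(X)\bigr)^{(-1)^{a+1}} .
\end{equation}
The next lemma is a form of Berthelot's comparison between rigid and crystalline cohomology.

\begin{lemma}\label{Rigid}
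There is a Frobenius equivariant equivalence
\[
R\Gamma_{\rig}(X)\simeq R\varprojlim_{\varphi_0}\bigl(\cN^0(X)[1/p]\bigr).
\]
\end{lemma}

\begin{proof}
Let $X_r\subset\PP^n_k$ be cut out by the $p^r$th powers of the local equations of $X$. It is again a local complete intersection, so $\cN^0(X_r)$ is its crystalline cohomology \cite[Section 3]{Bhatt}, \cite[Section 8.2]{BMS}. This is the de Rham cohomology of the completed divided power envelope $D_r$ of $X_r$ in $\PP^n_W$. If $g=(g_1,\dots,g_c)$ lifts a regular sequence of local equations of $X$, then there are natural maps
\[
\cO\langle g^{p^{r+1}}/p\rangle\to D_r\to\cO\langle g^{p^r}/p\rangle .
\]
After inverting $p$, the outer terms are the rings of functions on closed tubes that exhaust the open tube of $X$. Hence $R\Gamma_{\rig}(X)\simeq R\varprojlim_r(\cN^0(X_r)[1/p])$.

Now take the limit along Frobenius on both sides. The left side does not change. The $r$th power of the Frobenius of $X_r$ factors through $X$, so each restriction map $\cN^0(X_r)[1/p]\to\cN^0(X)[1/p]$ becomes an equivalence.
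\end{proof}

\begin{corollary}\label{Rational}
If $i>d$, then $\ZZ_p(i)(X)[1/p]=0$.
\end{corollary}

\begin{proof}
The map $\can$ is an equivalence after inverting $p$, so the complex in question is the fiber of $\varphi_0-p^i$ on $\cN^0(X)[1/p]$. As $\varphi_0$ acts invertibly on this fiber, we may first pass to the limit along $\varphi_0$. Finally, $\varphi-p^i$ is bijective on an isocrystal whose slopes are less than $i$.
\end{proof}

For a bounded complex with finite cohomology groups, let $\lambda$ denote the alternating sum of their lengths over $\ZZ_p$. For smooth $X$, the following formula is due to Milne \cite{Milne}.

\begin{proposition}\label{Zeta}
Let $k=\FF_q$ and $i>d$. The groups $H^a(\ZZ_p(i)(X))$ are finite, almost all of them vanish, and
\[
\prod_a\#H^a(\ZZ_p(i)(X))^{(-1)^a}=|\zeta(X,i)|_p^{-1}\,q^{-\chi(X,i)},
\]
where $\chi(X,i)=\sum_{0\leq j<i}(-1)^j(i-j)\,\chi(X,L\Omega^j_X)$.
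\end{proposition}

\begin{proof}
Each $L\Omega^j_X$ is a perfect complex. So by \eqref{Cofiber}, the cofiber of each map $t\colon\cN^{j+1}(X)\to\cN^j(X)$ is bounded with finite cohomology, and
\begin{equation}\label{CanIndex}
\lambda(\cofib(\can\colon\cN^i(X)\to\cN^0(X)))=[k:\FF_p]\,\chi(X,i).
\end{equation}
The complexes $\cN^j(X)$ are $p$-complete and bounded. They are therefore represented by bounded complexes of $p$-completed free $\ZZ_p$-modules, and maps between them are represented by chain maps. Choose such a model $L^0$ for $\cN^0(X)$, and represent $\cofib(\can)$ by a bounded complex of finite groups. After adding to $L^0$ a contractible complex of finite rank, we may assume that it surjects onto this complex. The kernel $L^i$ is a model for $\cN^i(X)$, and $\can$ is the inclusion $L^i\subset L^0$ of a subcomplex of finite index.

We claim that $\varphi_i$ is represented by a chain map $L^i\to L^0$ that is completely continuous, meaning that it has finite image modulo every power of $p$. For a bounded complex $L$ of completed free modules, let $\mathcal{C}(L)$ be the quotient of $\Hom^\bullet(L,L^0)$ by the subcomplex of completely continuous maps. The complex $\mathcal{C}(L)$ is derived $p$-complete, it is exact in $L$, and it is acyclic if $L$ is perfect. So the maps $t$ induce isomorphisms between the groups $H^0\mathcal{C}(\cN^j(X))$. Since $\varphi_jt=p\varphi_{j+1}$, the classes of $\varphi_i,\varphi_{i+1},\dots$ define a homomorphism from $\ZZ[1/p]$ to the derived $p$-complete group $H^0\mathcal{C}(L^i)$. Every such homomorphism is zero, and the claim follows.

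We obtain a completely continuous endomorphism $\theta$ of the complex of Banach spaces $V=L^i[1/p]=L^0[1/p]$, which represents $p^{-i}\varphi_0$. By Riesz theory \cite{Serre}, there is a $\theta$-stable decomposition $V=V'\oplus V''$ with the following properties. The summand $V'$ is finite-dimensional, the eigenvalues of $\theta$ on $V'$ have absolute value $\geq 1$, and $\theta^n\to0$ in norm on $V''$. The decomposition is canonical, so it is one of complexes.

By Lemma~\ref{Rigid}, $H^*_{\rig}(X)$ is the sum of $H^*(V')$ and $H^*(R\varprojlim_\theta V'')$. A polynomial in $\theta$ whose roots all have absolute value $\geq1$ is invertible on $V''$. So the eigenvalues of $\theta$ on the second summand would have absolute value $<1$. But the slopes of $\varphi$ are less than $i$, so all eigenvalues of $\theta$ on $H^*_{\rig}(X)$ have absolute value $>1$. It follows that $H^*(V')=H^*_{\rig}(X)$, and that $1-\theta$ is invertible on it.

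We now compare the cofibers of the two maps $1$ and $1-\theta$ from $L^i$ to $L^0$. Replace each of $L^i$ and $L^0$ by the sum of its intersections with $V'$ and $V''$. These subcomplexes have finite index, so this changes neither the finiteness of the cofibers nor the difference of their values of $\lambda$. We may then treat the two summands separately.

On $V''$, the lattice $\sum_{n\geq0}\theta^n(L^i\cap V'')$ contains $L^i\cap V''$ with finite index, because $\theta$ is completely continuous and $\theta^n\to0$. The map $1-\theta$ is an automorphism of this lattice. Hence $(1-\theta)(L^i\cap V'')$ and $L^i\cap V''$ have the same index in $L^0\cap V''$, in each degree. So $V''$ contributes nothing to the difference.

On $V'$ we have two maps of perfect complexes that are rational equivalences. The difference of the values of $\lambda$ is the valuation of the alternating product of the determinants of $1-\theta$ on $H^*(V')$. By \eqref{Trace} we conclude that
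\[
\lambda(\cofib(\can-\varphi_i))=\lambda(\cofib(\can))-v_p(\zeta(X,i)).
\]
The left side is $-\lambda(\ZZ_p(i)(X))$, so the proposition follows from \eqref{CanIndex}.
\end{proof}

\section{Weighted homogeneous singularities}

\noindent
In this section $f$ and $A$ are as in Theorem~\ref{Groups}, with $p\nmid e$. Euler's identity shows that $f$ lies in the ideal of its partial derivatives. These therefore form a regular sequence, and
\[
\Omega_f=\Omega^N_{k[z]}/df\wedge\Omega^{N-1}_{k[z]}
\]
has dimension $c_r$ in weight $r$. Note that $c_r=0$ unless $0<r<Ne$. For $m\geq1$ we put
\[
a_j(m)=c_{m+(N-j)e},\qquad \mu(m)=\sum_ja_j(m),
\]
so that $h_i(m)=\sum_{j\leq i}a_j(m)$. We have
\begin{equation}\label{Numerics}
a_j(m)=0\ \text{ for } j\leq m/e,\qquad\text{and}\qquad \mu(pm)=\mu(m).
\end{equation}
For the second assertion, evaluate $\sum c_rT^r$ at an $e$th root of unity $\xi$. The $l$th factor of the product is $-1$ if $\xi^{w_l}\neq1$, and $(e-w_l)/w_l$ otherwise. So the values at $\xi$ and $\xi^p$ agree, and Fourier inversion on $\ZZ/e$ gives the claim.

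We study the complex of graded $\Lambda$-modules
\[
\mathcal{M}_m=\bigl(R\Gamma_x\,\cN(A)\bigr)_m,\qquad m\geq1 .
\]
It is computed by the \v{C}ech complex of the graded localizations of $A$ at the $z_l$. In particular, $mt$ kills its cohomology by Lemma~\ref{Euler}.

\begin{lemma}\label{Hodge}
The degree $j$ part of $\mathcal{M}_m/(u,t)$ has cohomology of dimension $a_j(m)$ in degree $N$, of dimension $a_{j+1}(m)$ in degree $N-1$, and no other cohomology.
\end{lemma}

\begin{proof}
For $j<0$ everything vanishes, by \eqref{Numerics}. For $j\geq0$ we must compute the weight $m$ part of $R\Gamma_xL\Omega^j_A[-j]$. Let $K$ be the complex $(\Omega^\bullet_{k[z]},df)$, with the weights of $\Omega^l_{k[z]}$ raised by $(j-l)e$. By \eqref{Koszul}, $L\Omega^j_A[-j]$ is the cone of $f$ on the truncation of $K$ to the terms $l\leq j$. In the source of this cone, the weights are raised by a further $e$.

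The local cohomology of $\Omega^l_{k[z]}$ lies in weights $\leq0$. So the terms with $l>j$ contribute nothing in positive weights, either to the source or to the target, and we may omit the truncation. Now $K$ is a resolution of $\Omega_f[-N]$ with weights raised by $(j-N)e$. The module $\Omega_f$ has finite length and is killed by $f$, and the lemma follows.
\end{proof}

\begin{proposition}\label{Gauge}
Let $H$ be the free graded $\Lambda$-module with $a_l(m)$ generators in degree $l$ for each $l$. Then $\mathcal{M}_m\simeq(H/mtH)[-N]$.
\end{proposition}

\begin{proof}
We use the following form of Nakayama's lemma. Let $\mathcal{D}$ be a complex of graded $\Lambda$-modules that is $p$-complete in each graded degree. Suppose that $t$ is an equivalence in graded degrees $\ll0$ and that $u$ is an equivalence in graded degrees $\gg0$. If $\mathcal{D}/(u,t)$ lies in cohomological degrees $\leq a$, then so does $\mathcal{D}$. Indeed, each graded piece of $\mathcal{D}/u$ or $\mathcal{D}/t$ is a finite extension of graded pieces of $\mathcal{D}/(u,t)$, and $\mathcal{D}/p$ is an extension of these two.

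The complex $\mathcal{M}_m$ satisfies these hypotheses. For $u$, use \eqref{Cofiber}: the complex $F^j\dR_A$ vanishes in weight $m$ for $j>m$, and $F^j\dR$ vanishes on the complement of $x$ for $j>d$. So $\mathcal{M}_m$ lies in degrees $\leq N$, and a basis of $H^N(\mathcal{M}_m/(u,t))$ lifts to a map $H[-N]\to\mathcal{M}_m$. By Lemma~\ref{Hodge}, the reduction of its cofiber is concentrated in degree $N-1$. The same argument then shows that the cofiber is a free module in that degree. Thus $\mathcal{M}_m$ is a two-term complex
\[
\Theta\colon H'\to H
\]
in degrees $N-1$ and $N$, where $H'$ is a copy of $H$ with the degrees of the generators lowered by one.

Since $mt$ kills the cokernel of $\Theta$, the map $mt\colon H'\to H$ factors as $\Theta\Theta'$ for a graded endomorphism $\Theta'$ of $H'$. It suffices to show that $\Theta'$ is invertible. Its determinant has degree zero, so it lies in $W$. In a graded degree $j\ll0$, the factorization reads $m=\Theta\Theta'$ on $W^{\mu(m)}$, and the cokernel of $\Theta$ is $H^N(\mathcal{M}_m^0)$. So $\Theta'$ is invertible if and only if this module has length $v_p(m)\mu(m)$.

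We argue by induction on $v_p(m)$. If $p\nmid m$, the module is killed by a unit, so it vanishes. If $p\mid m$, then $\varphi_j$ is an equivalence $\mathcal{M}^j_{m/p}\to\mathcal{M}^0_m$ for $j\gg0$. By the inductive hypothesis, the source is $(W/m)^{\mu(m/p)}[-N]$. This has the required length by \eqref{Numerics}.
\end{proof}

For $i\geq0$, let $P(i)$ be the summand of $R\Gamma_x\ZZ_p(i)(A)$ formed by the positive weights. It is the fiber of $\varphi_i-\can$ from the completed sum of the $\mathcal{M}^i_m$ to the completed sum of the $\mathcal{M}^0_m$.

\begin{proposition}\label{Kernel}
Suppose that $i>d$ or that $p\geq ie$. Then $h_i(m)\geq h_i(pm)$ for all $m\geq1$, and
\[
P(i)\simeq\bigoplus_{m\geq1}(W/pm)^{\oplus(h_i(m)-h_i(pm))}[-N].
\]
\end{proposition}

\begin{proof}
Write $M^j_m=H^N(\mathcal{M}^j_m)$. By Proposition~\ref{Gauge}, a generator of degree $l$ contributes to $M^j_m$ a summand $W/pm$ if $l\leq j$, and a summand $W/m$ if $l>j$. So $M^0_m$ is free of rank $\mu(m)$ over $W/m$, and
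\[
M^i_m=Y_m\oplus Z_m,\qquad Y_m=(W/pm)^{h_i(m)},\quad Z_m=(W/m)^{\mu(m)-h_i(m)},
\]
where $Y_m$ comes from the generators with $l\leq i$ and $Z_m$ from those with $l>i$. The map $\can=t^i$ embeds $Z_m$ as a direct summand of $M^0_m$, and $\can(M^{i+1}_m)\subset\can(Z_m)+pM^0_m$. For $j\gg0$ we have $\varphi_i=\varphi_ju^{j-i}$ with $\varphi_j$ bijective. So $\varphi_i$ embeds $Y_m$ as a direct summand of $M^0_{pm}$, and it maps $Z_m$ into $pM^0_{pm}$. We twist the $W$-module structure in weight $m$ by the $v_p(m)$th power of Frobenius, so that all maps are $W$-linear.

We claim that
\begin{equation}\label{Span}
\varphi_i(Y_m)+\can(Z_{pm})=M^0_{pm}.
\end{equation}
If $p\geq ie$, then $h_i(pm)=0$ by \eqref{Numerics}, and the second term is already everything. Suppose that $i>d$. By Lemma~\ref{Bounds}, the cofiber of $C_i\dR_A\oplus F^{i+1}\dR_A\to\dR_A$ lies in degrees $<N$. This cofiber vanishes on the smooth locus, so it agrees with its cohomology with support in $x$. Taking the weight $pm$ part and using \eqref{Cofiber}, we find that $\varphi_i(M^i_m)$ and $\can(M^{i+1}_{pm})$ generate $M^0_{pm}$ modulo $p$. This gives \eqref{Span}.

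By \eqref{Span} we may choose a decomposition $Y_m=Y'_m\oplus Y''_m$ into free $W/pm$-modules such that
\begin{equation}\label{Block}
(\varphi_i,-\can)\colon Y'_m\oplus Z_{pm}\to M^0_{pm}
\end{equation}
is an isomorphism. Then $Y'_m$ has rank $h_i(pm)$, and $Y''_m$ has rank $h_i(m)-h_i(pm)$.

Let $m_0=(i+1)e$. For $m\geq m_0$, all generators have degree $>i+1$. In these weights $t\colon M^{i+1}_m\to M^i_m$ and $\can$ are isomorphisms, and $\varphi_i=p\varphi_{i+1}t^{-1}$. So the weights $m\geq m_0$ form a subcomplex of $P(i)$ that is acyclic modulo $p$, and hence acyclic. Therefore $P(i)$ is the complex
\[
\varphi_i-\can\colon\bigoplus_{m<m_0}M^i_m\to\bigoplus_{m<m_0}M^0_m
\]
in degrees $N$ and $N+1$.

Restrict this map to $\bigoplus_{m<m_0}(Y'_m\oplus Z_m)$. We have $Y'_m=0$ when $pm\geq m_0$, and $Z_m=M^0_m=0$ when $p\nmid m$. So the restriction is a square matrix with the isomorphisms \eqref{Block} on the diagonal. Its other entries are $\varphi_i|Z_m$, whose image is divisible by $p$, and $\can|Y'_m$, which goes from the block of weight $pm$ to the block of weight $m$. Modulo $p$ the matrix is triangular, so the restriction is surjective. Its source and target have the same finite length, so it is bijective. It follows that $\varphi_i-\can$ is surjective, and that its kernel projects isomorphically onto $\bigoplus_mY''_m$.
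\end{proof}

\section{Topological cyclic homology and $K$-theory}

\noindent
We now assemble the results of the previous sections. The following theorem contains Theorem~\ref{Vanishing}.

\begin{theorem}\label{Comparison}
Let $B$ be a localization of $k[z]/(f)$ whose only singular point is $x$. For $i>d$, the complex $\ZZ_p(i)(B)\simeq\ZZ_p(i)(R)$ is concentrated in degree $N$, where it has finite exponent. For $n>d$, the group $K_n(B)$ is the direct sum of a uniquely $p$-divisible group and
\[
K_n(B)\{p\}\simeq
\begin{cases}
H^N(\ZZ_p(i)(R)) & \text{if } n=2i-N,\\
0 & \text{if } n\equiv d \pmod 2.
\end{cases}
\]
\end{theorem}

\begin{proof}
Let $i>d$, and let $X\subset\PP^N_k$ be the closure of the hypersurface $f=0$. The sheaf $\ZZ_p(i)$ vanishes on the smooth locus of $X$, and $x$ is an isolated point of the singular locus. So $R\Gamma_x\ZZ_p(i)$ is a direct summand of $\ZZ_p(i)(X)$, and its cohomology is torsion by Corollary~\ref{Rational}. By Proposition~\ref{TwoDegrees}, it is concentrated in degree $N$. A derived $p$-complete torsion group has finite exponent \cite{BhattTorsion}. This proves the first assertion.

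Consider the spectral sequence from $H^{2i-n}(\ZZ_p(i)(B))$ to $\TC_n(B;\ZZ_p)$, in a total degree $n>d$. If $i\leq d$, then $2i-n<i$, and the term vanishes by Proposition~\ref{TwoDegrees}(1). So the only possible term is $H^N(\ZZ_p(i)(B))$ with $n=2i-N$. It receives no differential, because all terms of total degree $n+1$ vanish. It supports none, because the differentials raise both $i$ and the cohomological degree. Hence $\TC_n(B;\ZZ_p)$ is given by the displayed formula.

Every residue field $\kappa$ of $B$ satisfies $[\kappa:\kappa^p]\leq p^d$. By \cite[Theorem C]{CMM}, the trace map $K(B)/p^r\to\TC(B)/p^r$ is then an equivalence in degrees $\geq\max(d,1)$, for all $r$. So $K_n(B;\ZZ_p)\simeq\TC_n(B;\ZZ_p)$ for $n>d$. These groups have finite exponent, so their torsion-free quotients $\Hom(\QQ_p/\ZZ_p,K_{n-1}(B))$ vanish. Thus for $n>d$ the derived $p$-completion of $K_n(B)$ is $K_n(B;\ZZ_p)$. The arithmetic square now gives $K_n(B)\simeq K_n(B;\ZZ_p)\oplus K_n(B)[1/p]$.
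\end{proof}

\begin{proof}[Proof of Theorem~\ref{Groups}]
The groups $K_*(A,\fm)$ are $p$-primary torsion \cite{Weibel}, and $K_n(k)$ is uniquely $p$-divisible for $n>0$. So $K_n(A,\fm)=K_n(A)\{p\}$ for $n>0$. The complex $\ZZ_p(i)$ of a graded ring splits according to the sign of the weight. Let $i>d$. The algebra $A$ has no negative weights, its weight zero part $\ZZ_p(i)(k)$ vanishes, and $\ZZ_p(i)$ vanishes on $U=\operatorname{Spec}A\smallsetminus\{x\}$. Hence $\ZZ_p(i)(A)\simeq P(i)$. The first assertion follows from Theorem~\ref{Comparison} and Proposition~\ref{Kernel}.

Now suppose that all $w_l=1$ and that $p\geq de$. The blow-up $Y$ of $x$ is a line bundle over the smooth scheme $E=\operatorname{Proj}A$, so $K(Y)\simeq K(E)$. The fiber of the cyclotomic trace takes the blow-up square to a cartesian square \cite{LT}. Therefore $K(A,\fm;\ZZ_p)$ is the total fiber of $\TC(-;\ZZ_p)$ on this square.

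Taking fibers along $A\to k$ and $E\to Y$ removes the weight zero parts. In positive weights $\cN(Y)\simeq\cN(U)$, because locally on $E$ the map in question is induced by $B[s]\to B[s^{\pm1}]$. So the total fiber has a complete filtration with graded pieces $P(i)[2i]$, for $i\geq0$. Proposition~\ref{Kernel} applies to all of them, and the spectral sequence collapses for parity reasons. The resulting groups have finite exponent, so as before they agree with the torsion groups $K_*(A,\fm)$. Since $h_i=0$ for $i\leq0$, the formula holds for all $i\in\ZZ$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Orders}]
We use Poonen's Bertini theorem \cite[Theorem 1.2]{Poonen}. It says that in every large degree there is a hypersurface in $\PP^N_k$ that has a prescribed finite jet at $x$ and is smooth away from $x$. In particular there are smooth hypersurfaces of every large degree. The pencil joining one of them to a homogenization of $f$ gives a smoothing.

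We first make a given smoothing $F$ projective. Let $\mathfrak{n}$ be the maximal ideal of the henselization of $k[s,z]$ at the origin. The ideal $\mathfrak{j}=(F,\partial F/\partial z_1,\dots,\partial F/\partial z_N)$ is $\mathfrak{n}$-primary. Choose $g\in k[z]$ with $g-f\in\mathfrak{n}\mathfrak{j}^2$ whose homogenization, in some degree $D\geq\deg F$, defines a hypersurface $X$ that is smooth away from $x$. Put $G=F+g-f$. By Tougeron's implicit function theorem \cite[Section 5]{Artin}, there are $\epsilon_0,\dots,\epsilon_N\in\mathfrak{n}\mathfrak{j}$ with
\[
(1+\epsilon_0)\,F(s,z_1+\epsilon_1,\dots,z_N+\epsilon_N)=G .
\]
So $F$ and $G$ define isomorphic henselian germs over the $s$-line. Homogenizing $G$ in degree $D$, we obtain a flat projective family $\cX$ over $k[[s]]$ with special fiber $X$. It is smooth away from $x$, and its vanishing cycles at $x$ are $\Phi$. Moreover $\ZZ_p(i)(X)\simeq\ZZ_p(i)(R)$ for $i>d$. By Theorem~\ref{Comparison} and Proposition~\ref{Zeta},
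\begin{equation}\label{OrderFormula}
\bigl(\#K_{2i-N}(R)\{p\}\bigr)^{(-1)^d}=|\zeta(X,i)|_p\;q^{\chi(X,i)}.
\end{equation}

Let $e_0$ and $e_\eta$ be the $\ell$-adic Euler characteristics of the geometric special and generic fibers of $\cX$. Let $\Delta_0$ and $\Delta_\eta$ be the alternating products of the determinants of $\Fr$ on their cohomology. The exact sequence of vanishing cycles gives
\begin{equation}\label{VanishingCycles}
e_\eta-e_0=(-1)^d\mu,\qquad \Delta_\eta/\Delta_0=\det(\Fr\mid\Phi)^{(-1)^d},
\end{equation}
and Poincar\'e duality gives $\Delta_\eta^2=q^{de_\eta}$.

The complexes $L\Omega^j_{\cX/k[[s]]}$ are perfect and commute with base change, so $\chi(X,L\Omega^j_X)=\chi(\cX_\eta,\Omega^j)$. By Serre duality, the numbers $(-1)^j\chi(\cX_\eta,\Omega^j)$ are symmetric under $j\mapsto d-j$. Their sum is the degree of the top Chern class of $\cX_\eta$, which is $e_\eta$. Hence
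\[
\chi(X,i)=(i-d/2)\,e_\eta .
\]

Write $\zeta(X,s)=Z(q^{-s})$. As $T\to\infty$, the function $Z(T)\in\QQ(T)$ has leading term $(-T)^{-e_0}\Delta_0^{-1}$. So $\Delta_0$ is a rational number independent of $\ell$. It is an $\ell$-adic unit for every $\ell\neq p$, so it is a power of $p$ up to sign. By \eqref{VanishingCycles}, $\det(\Fr\mid\Phi)^2$ is therefore a power of $p$. By the bound on the slopes of rigid cohomology, every reciprocal zero or pole $\alpha$ of $Z$ satisfies $|\alpha q^{-i}|_p>1$. So the $p$-adic absolute value of $Z(q^{-i})$ is that of its leading term, namely
\[
|\zeta(X,i)|_p=q^{-ie_0}|\Delta_0|,
\]
where $|\Delta_0|$ is the ordinary absolute value. The right side of \eqref{OrderFormula} is thus
\[
q^{i(e_\eta-e_0)}\,|\Delta_0|\,q^{-de_\eta/2}=\bigl(q^{\,i\mu-\nu}\bigr)^{(-1)^d},
\]
by \eqref{VanishingCycles}. This proves the theorem.
\end{proof}

\begin{remark}\label{Examples}
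The values of $\mu$ and $\nu$ quoted in the introduction follow from \eqref{VanishingCycles}. Let $\widetilde X\to X$ be the minimal resolution, with Euler characteristic $\tilde e$. For a curve, the genus formula gives $e_\eta=\tilde e-2\delta$, while $e_0=\tilde e-b+1$ and $|\Delta_0|=q^{\tilde e/2}$. So $\mu=2\delta-b+1$ and $\nu=\delta$. For a rational double point whose Dynkin diagram has rank $\rho$, Noether's formula gives $e_\eta=\tilde e$, while $e_0=\tilde e-\rho$ and $|\Delta_0|=q^{\tilde e-\rho}$. So $\mu=\nu=\rho$. Finally, $f=z^e$ has $\mu=e-1$ and $\nu=0$, whether or not $p$ divides $e$. This agrees with the order $q^{i(e-1)}$ of the group $\WW_{ie}(k)/V_e\WW_i(k)$ found in \cite{HM}.
\end{remark}

\end{document}
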